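\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\lo}{\mathtt{o}}
\newcommand{\lb}{\mathtt{b}}
\newcommand{\ls}{\mathtt{s}}
\newcommand{\ltt}{\mathtt{t}}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\dimm}{dim_M}
\DeclareMathOperator{\dimum}{\overline{dim}_M}
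\DeclareMathOperator{\diml}{dim_L}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{The dimension of the trapped set for balls in three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hausdorff and Minkowski dimensions of the set of billiard trajectories trapped between three or more balls in $\R^3$, for every configuration satisfying the no-eclipse condition. The two dimensions agree, and they are given by the zero of the singular value pressure if and only if the centres are not coplanar. Neither domination nor smoothness of the holonomies is assumed. It follows that, for four or more balls, the dimension is discontinuous exactly at the coplanar configurations.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{open billiard} is the motion of a point which travels along straight lines in the exterior of finitely many strictly convex obstacles and is reflected elastically at their boundaries. The trajectories that stay bounded in both directions of time form the \emph{trapped set}. If no obstacle meets the convex hull of two others, then the collisions on these trajectories form a horseshoe $K$, see \cite{Ikawa} and \cite{PetkovStoyanov}. In the plane the stable and unstable bundles are one-dimensional, and the dimension of $K$ is obtained from Bowen's equation \cite{McCluskeyManning}; explicit estimates are in \cite{Kenny}. Here we take the obstacles to be balls in $\R^3$. An oblique reflection then expands a wavefront at two different rates, so the dynamics is not conformal. Moreover, the holonomies are in general only H\"older continuous, and so need not preserve dimension.

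The dimension of such trapped sets has mostly been studied numerically and heuristically. Hunt, Ott, and Yorke \cite{HuntOttYorke} proposed that for typical systems the dimension of the natural measure of a chaotic saddle is determined by Lyapunov exponents and the escape rate. Sweet and Ott \cite{SweetOtt} tested this on a three-dimensional billiard. The dimension of the trapped set of four balls was computed numerically in \cite{EberspacherMainWunner}, because it is the exponent in the fractal Weyl law for scattering resonances; the upper bound in that law is a theorem \cite{NSZ}. On the rigorous side, Wright \cite{Wright} bounded the Hausdorff dimension from above and below in terms of distances, curvatures, and collision angles. To our knowledge, the dimension has not been determined for any configuration of balls with non-coplanar centres.

The candidate for the answer comes from self-affine sets. Falconer \cite{Falconer} showed that their dimension is typically the zero of a pressure built from singular values, and B\'ar\'any, Hochman, and Rapaport \cite{BHR} proved this in the plane under explicit hypotheses. For nonlinear repellers the zero of the pressure is an upper bound, see \cite{CaoPesinZhao} and \cite{FengSimon}. The result closest to ours is due to Li, Pan, Tong, and Xu \cite{LPTX}, who prove equality for surface repellers that have a dominated splitting and satisfy a non-integrability condition. This does not cover billiards. Collapsing the stable manifolds of $K$ does not in general produce a smooth map, and the unstable bundle of a configuration of balls never has a dominated splitting. A further difficulty is to pass from stable and unstable slices to the whole set, see \cite{HasselblattSchmeling}.

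We prove that the Hausdorff and Minkowski dimensions of $K$ both equal twice the zero of the singular value pressure, unless the centres of the balls lie in a plane (Theorem \ref{thm:main}). In that case the billiard is planar and the dimension is strictly smaller. Thus the dimension is determined for every configuration, and it jumps as soon as one of four or more coplanar centres is moved off the plane.

The cylinder sets in an unstable manifold are long and thin, and the issue is whether many of them can line up. We build a subsystem in which the direction of these cylinders depends so irregularly on the past that the analytic stable manifolds cannot follow it. This yields exponential separation without any regularity of the holonomies, and it is the main new step.

Several tools are borrowed. The entropy argument is that of Hochman \cite{Hochman}, as developed in \cite{BHR} and by Ren and Shen \cite{RenShen}, who also derive separation from analyticity. Adding branches to a dominated horseshoe to destroy integrability is done in \cite{LPTX}. The principle that a non-smooth invariant line field is quantitatively non-integrable appears in \cite{TsujiiZhang} and \cite{EPZ}, and matrices attached to homoclinic loops appear in \cite{BonattiViana}. Invariant cones with disjoint images are used to separate the directions of cylinders in \cite{HueterLalley} and \cite{KaenmakiShmerkin}.

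Notation and known facts are gathered in \S \ref{sec:billiards}. In \S \ref{sec:twisted} we define the subsystems, prove an entropy estimate, and state the main theorem, which is proved in \S \ref{sec:proof}. The subsystems are constructed in \S \ref{sec:construction}, and \S \ref{sec:examples} contains examples and open questions.

\section{Open billiards} \label{sec:billiards}

All logarithms are to base $2$. A \emph{configuration} is a family of disjoint closed balls $O_1,\ldots,O_\kappa \subset \R^3$, $\kappa \ge 3$, satisfying the \emph{no-eclipse condition}
\[
  \conv(O_i \cup O_j) \cap O_k = \emptyset
\]
for distinct $i,j,k$. Let $M$ be the four-dimensional manifold of unit vectors based on the spheres and pointing strictly outwards. Let $F$ be the partially defined map taking one collision to the next, and let $K \subset M$ be the set on which all forward and backward iterates of $F$ are defined. The trapped set of the flow is locally bi-Lipschitz equivalent to the product of $K$ and an interval, so its dimensions are those of $K$ plus one.

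The following facts are classical, see \cite{Ikawa}, \cite{PetkovStoyanov}, and \cite{NSZ}. Near $K$ the map $F$ is a real analytic symplectic diffeomorphism, and $K$ is a compact locally maximal hyperbolic set with $\dim E^u = \dim E^s = 2$. Recording the balls visited conjugates $F|_K$ to the shift on the sequences $(z_j)_{j \in \mathbb{Z}}$ in $\{1,\ldots,\kappa\}$ with $z_j \ne z_{j+1}$. We identify each point with its itinerary. Time reversal is an analytic involution $\iota$ with $\iota F \iota = F^{-1}$ and $(\iota z)_j = z_{-j}$. We write $p$ for the point with $p_j = 1$ for even $j$ and $p_j = 2$ for odd $j$.

Partition $K$ into small cylinder sets. Around each of them fix an analytic chart $(\xi,\eta) \in \R^2 \times \R^2$ in which $E^u$ and $E^s$ are close to the $\xi$-plane and the $\eta$-plane, respectively. We identify $E^u_z$ with $\R^2$ by means of $d\xi$. The chart containing $p$ is centred at $p$ and has $E^u_p$ and $E^s_p$ as coordinate planes, and $d\xi$ assigns to a vector of $E^u_p$ the displacement of its base point in the tangent plane of $\partial O_1$. Let $B_n(z)$ be the matrix of $DF^n \colon E^u_z \to E^u_{F^nz}$, and put $B = B_1$.

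For a matrix $A$ with singular values $\alpha_1 \ge \alpha_2$, let $\fii^t(A) = \alpha_1^t$ if $0 \le t \le 1$, and $\fii^t(A) = \alpha_1\alpha_2^{t-1}$ if $1 \le t \le 2$. Summing over admissible words, set
\[
  S_n(t) = \sum_{w_0 \cdots w_{n-1}} \sup\bigl\{ \fii^t(B_n(z)^{-1}) : z_0 \cdots z_{n-1} = w_0 \cdots w_{n-1} \bigr\}.
\]
This sequence is submultiplicative, and the \emph{singular value pressure}
\begin{equation} \label{eq:pressure}
  P(t) = \lim_{n \to \infty} \tfrac1n \log S_n(t) = \inf_n \tfrac1n \log S_n(t)
\end{equation}
is continuous, strictly decreasing, and independent of the charts.

Let $\mu$ be an ergodic invariant measure on $K$ for $F$ or for an iterate of $F$. Let $h$ be its entropy and $\pm\chi_1, \pm\chi_2$ its Lyapunov exponents, where $0 < \chi_1 \le \chi_2$. Its \emph{Lyapunov dimension} is
\[
  \diml(\mu) = \min\{ h/\chi_1,\; 1 + (h-\chi_1)/\chi_2 \}.
\]
By the subadditive variational principle \cite{CaoFengHuang}, $P(t)$ is the maximum of $h + \lim \frac1n \int \log \fii^t(B_n^{-1})\,d\mu$ over the $F$-ergodic measures. We have $P(0) > 0$, and Ruelle's inequality $h \le \chi_1+\chi_2$ gives $P(2) \le 0$. Hence $P$ has a unique zero $s \in (0,2]$, and
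\begin{equation} \label{eq:variational}
  s = \max\{ \diml(\mu) : \mu \text{ is ergodic for } F \}.
\end{equation}

We need two results from smooth ergodic theory. They are stated in the literature for globally defined diffeomorphisms, but they involve only a neighbourhood of the support of the measure.

\begin{theorem}[{\cite{LedrappierYoung}, \cite{BPS}}] \label{thm:LY}
  For $\mu$ as above, the conditional measures on local unstable and stable manifolds are almost surely exact dimensional, with constant dimensions $d^u$ and $d^s$. The measure $\mu$ is exact dimensional with dimension $d^u + d^s$. If $\chi_1 = \chi_2$, then $d^u = d^s = h/\chi_1$.
\end{theorem}

\begin{lemma} \label{thm:katok}
  Let $\mu$ be ergodic for $F$ with $h > 0$ and $\chi_1 < \chi_2$, and let $\delta > 0$. There are a subshift $K_0 \subset K$ of entropy greater than $h - \delta$ and a constant $C$ with the following property. If $z \in K$ and the word $z_0 \cdots z_n$ or its reverse occurs in $K_0$, then the singular values $\sigma_1 \le \sigma_2$ of $B_n(z)$ satisfy
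  \[
    |\log \sigma_i - n\chi_i| \le n\delta + C, \qquad i \in \{1,2\}.
  \]
  The estimate also holds, with the same subshift, for all nearby configurations.
\end{lemma}

\begin{proof}
  Katok's theorem, in the form \cite[Theorem 3.3]{ACW}, gives a horseshoe $K_0$ of entropy greater than $h-\delta$ which lies near the support of $\mu$, and hence in $K$. It has a dominated splitting into four line bundles whose growth rates are uniformly within $\delta/4$ of $\pm\chi_1,\pm\chi_2$. Therefore, over $K_0$ and over $\iota K_0$, an iterate of $B$ strictly preserves a field of cones, and the growth rates of the vectors in these cones and of the determinant are close to $\chi_2$ and $\chi_1+\chi_2$. These properties persist in a neighbourhood of either set, and under uniformly small changes of $B$. An orbit segment as in the statement stays in such a neighbourhood except for a bounded number of steps at each end. Finally, by structural stability, $B$ depends continuously on the configuration, uniformly in the itinerary.
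\end{proof}

Suppose that a trapped trajectory visits only balls whose centres lie in a plane $\Pi$. As it is determined by its itinerary, it is fixed by the reflection in $\Pi$, and so lies in $\Pi$. The reflection splits $E^u$ along it into a \emph{parallel} and a \emph{perpendicular} invariant line bundle. On either bundle the width of a wavefront is multiplied by $1 + \tau_n\beta_n$ during the $n$th flight. Here $\tau_n$ is the length of the flight, and the curvatures $\beta_n > 0$ are the continued fractions determined by
\begin{equation} \label{eq:mirror}
  \beta_n = k_n + \frac{1}{\tau_{n-1} + 1/\beta_{n-1}}, \qquad
  k_n^{\parallel} = \frac{2}{r_n\cos\phi_n}, \qquad
  k_n^{\perp} = \frac{2\cos\phi_n}{r_n},
\end{equation}
where $r_n$ is the radius of the ball and $\phi_n$ the angle of incidence, see \cite{BCST}. Thus the parallel expansion is never smaller than the perpendicular one, and it is strictly larger after an oblique collision. The $n$th collision is oblique whenever $z_{n-1} \ne z_{n+1}$.

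We also need to follow chords of unstable manifolds. Fix a large $n_0$, and call $(z,y) \in K \times K$ an \emph{unstable pair} if $z_j = y_j$ for all $j \le n_0$. Its \emph{chord} $v(z,y) = \xi(y) - \xi(z)$ has length comparable to the distance from $z$ to $y$. Local unstable manifolds are uniformly $C^2$, so the error $e = v(Fz,Fy) - B(z)v(z,y)$ is $O(|v|^2)$. Put $B(z,z) = B(z)$ and, for $y \ne z$, put $B(z,y) = B(z) + ev^*/|v|^2$, where $v^*$ is the transpose of $v$. Then
\begin{equation} \label{eq:secant}
  v(Fz,Fy) = B(z,y)v(z,y), \qquad B(z,y) = B(z) + O(|v(z,y)|),
\end{equation}
and the inverses of these matrices are bounded since $n_0$ is large. If $e$ and $v$ change by at most $d \le |v|/2$, then $ev^*/|v|^2$ changes by $O(d/|v|)$. As this term is also $O(|v|)$, the function $B(z,y)$ is H\"older continuous. Products along orbits are denoted by $B_n(z,y)$.

Give $K$ the metric $\vartheta^{\min\{|j| : z_j \ne y_j\}}$, where $\vartheta < 1$ is so close to $1$ that $\xi$, $\eta$, $E^u$, $E^s$, and $B(z,y)$ are Lipschitz. The word Lipschitz always refers to this metric when it is applied to functions of itineraries.

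\section{Twisted horseshoes} \label{sec:twisted}

A \emph{loop} of length $\ell$ is an admissible word $u_0 \cdots u_\ell$ with $u_0 = u_\ell = 1$. Loops are concatenated by identifying their end symbols, and we write $\lo = 121$. An \emph{alphabet} is a set $I$ of $N \ge 2$ loops of a common length $\ell$ which is closed under reversal and whose elements begin and end with $\lo^{m_0}$. The constant $m_0 \ge n_0$ depends only on the configuration, and is chosen before Lemma \ref{thm:graphs}.

The bi-infinite concatenations of letters, with a letter starting at time $0$, form a subset of $K$ on which $T = F^\ell$ is the full shift. We write its points as $z = (a,x)$, with a \emph{past} $a \in I^-$ and a \emph{future} $x \in I^+$, so that $T(a,ix) = (ai,x)$. The first $n$ letters of $x$ are denoted by $x|_n$. The uniform Bernoulli measure is denoted by $\mu_I$, or by $\PP$ in probabilistic arguments.

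Put $\BB^n(z) = B_{n\ell}(z)$ and $v(a;x,x') = v((a,x),(a,x'))$. For $w \in I^n$ put $\BB_w(a;x,x') = B_{n\ell}((a,wx),(a,wx'))$, so that
\begin{equation} \label{eq:chords}
  v(aw;x,x') = \BB_w(a;x,x')\,v(a;wx,wx').
\end{equation}

\begin{definition} \label{def:twisted}
  An alphabet $I$ is \emph{twisted} if the following three conditions hold.
  \begin{enumerate}
    \item[(T1)] There is a proper closed interval $Y$ of lines through the origin which every $\BB^1(z)$ maps into its interior. We then write $L(z)$ for the line $\bigcap_n \BB^n(T^{-n}z)Y$.
    \item[(T2)] If $x \in I^+$ and $V \colon I^- \to \R^2$ is a Lipschitz map with $V(a) \in L(a,x)$ for all $a$, then $V = 0$.
    \item[(T3)] If $a \in I^-$ and a $C^2$ function defined near $\{ \xi(a,x) : x \in I^+ \}$ vanishes on this set, then so does its gradient.
  \end{enumerate}
\end{definition}

Condition (T1) says that the subsystem is dominated, and $L$ is its strong unstable direction. As usual for strictly invariant cones, $L$ is invariant and H\"older continuous, and
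\begin{equation} \label{eq:cone}
  \|\BB^n(z)\| \asymp \|\BB^n(z)|_{L(z)}\|
\end{equation}
uniformly in $z$ and $n$; compare \cite[Lemma 4.1]{KaenmakiShmerkin}. Condition (T2) says that $L$ is nowhere Lipschitz along stable manifolds. Condition (T3) says that no piece of an unstable slice lies on a smooth curve. Since $I$ is closed under reversal, the same then holds for stable slices.

The next proposition turns separation into entropy. It is a version of Hochman's theorem \cite{Hochman} for maps which depend on the whole past. We have not found it in this form, so we give the proof.

For a bounded random variable $X$, a $\sigma$-algebra $\FF$, a real $t$, and an integer $m \ge 1$, let $H_t(X|\FF)$ be the conditional entropy of $\lfloor 2^tX \rfloor$, and let $H_t^m = H_{t+m} - H_t$. We use the same notation for measures. If $X$ is real valued, then $H_t^m(X|\FF)$ lies in $[0,m]$ and does not increase when $\FF$ is enlarged. It changes by $O(1)$ if we add to $X$ an $\FF$-measurable variable or a variable of size $O(2^{-t-m})$. Moreover, $|H_t - H_{t'}| \le |t-t'| + O(1)$, and hence
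\begin{equation} \label{eq:average}
  \frac1m \int_{t_1}^{t_2} H_t^m \,dt = H_{t_2} - H_{t_1} + O(m).
\end{equation}
We use the inverse theorem \cite[Theorem 2.7]{Hochman} in the following form, obtained by averaging over components. Given $\eps > 0$, an integer $m$, and a bound for the diameters of the supports, there is $\delta > 0$ such that for all large $n$ and all probability measures $\theta,\nu$ on $\R$ with $H_n(\theta * \nu) < H_n(\nu) + \delta n$, all but $\eps n$ of the integers $k \in [1,n]$ satisfy
\begin{equation} \label{eq:inverse}
  H_k^m(\nu) \ge (1-\eps)m \quad \text{or} \quad H_k^m(\theta) \le \eps m.
\end{equation}

\begin{proposition} \label{thm:entropy}
  Let $(a,x) \mapsto \pi_a(x)$ be a continuous real function on $I^- \times I^+$ such that
  \begin{equation} \label{eq:affine}
    \pi_a(wx) = t_a(w) + r_a(w)\pi_{aw}(x), \qquad r_a(ww') = r_a(w)r_{aw}(w')
  \end{equation}
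  for all finite words $w,w'$. Assume that the functions $a \mapsto r_a(i)$, $i \in I$, are H\"older continuous and nowhere zero, and that $r_a(w) \to 0$ uniformly as the length of $w$ grows. Suppose there is $C$ such that
  \begin{equation} \label{eq:separation}
    \PP\{ a : |\pi_a(x) - \pi_a(x')| < 2^{-Cn} \} \le N^{-3n}
  \end{equation}
  whenever $x|_n \ne x'|_n$. Let $\chi = -\EE\log|r_a(x_1)|$, and let $\nu_a$ be the law of $\pi_a(x)$ for fixed $a$. Then $H_t(\nu_a)/t$ converges in $L^1(\PP)$, as $t \to \infty$, to a constant $\gamma \ge \min\{1, (\log N)/\chi\}$.
\end{proposition}

\begin{proof}
  After replacing $I$ by a power, we may assume that $|r_a(i)| \le \frac12$. Write $X = \pi_a(x)$, $a^j = ax_1 \cdots x_j$, and $f_m(a) = H_m(\nu_a)/m$. Each $a^j$ has law $\PP$.

  We first prove the convergence. Let $\tau(t)$ be the least $j$ with $|r_a(x|_j)| \le 2^{-t}$. Conditioning on $x|_{\tau(t)}$ and using \eqref{eq:affine}, we get
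  \begin{equation} \label{eq:concave}
    \tfrac1m H_t^m(\nu_a) \ge \EE\bigl( f_m(a^{\tau(t)}) \mid a \bigr) - O(1/m).
  \end{equation}
  The set of $t$ with $\tau(t) = j$ is an interval of length $\omega(a^j)$, where $\omega(ai) = -\log|r_a(i)|$. Let $d\widetilde\PP = \chi^{-1}\omega\,d\PP$; this probability measure is comparable to $\PP$. Average \eqref{eq:concave} over $t \in [0,n]$. By \eqref{eq:average} and the ergodic theorem,
  \[
    \liminf_{n \to \infty} f_n(a) \ge \int f_m \,d\widetilde\PP - O(1/m)
  \]
  almost surely. Thus $\liminf f_n \ge \gamma := \limsup_m \int f_m\,d\widetilde\PP$. As the $f_n$ are uniformly bounded, $f_n \to \gamma$ in $L^1$. Put $\eps_m = \|f_m - \gamma\|_1 + 1/m$.

  Assume from now on that $\gamma < 1$. We claim that for every $\eps > 0$ there are $\delta > 0$ and, for all large $n$, sets $\Omega_n \subset I^-$ with $\PP(\Omega_n) \ge 1-\eps$, such that
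  \begin{equation} \label{eq:growth}
    H_n(\theta * \nu_a) \ge H_n(\nu_a) + \delta n
  \end{equation}
  whenever $a \in \Omega_n$, $H_n(\theta) \ge \eps n$, and the support of $\theta$ has diameter below a given bound. If $t$ is uniform in $[0,n]$, then the law of $a^{\tau(t)}$ is at most a constant times $\PP$. So by \eqref{eq:concave} the negative part of $\frac1m H_t^m(\nu_a) - \gamma$ has mean $O(\eps_m)$. The mean of the function itself tends to zero as $n \to \infty$, by \eqref{eq:average}. Hence
  \begin{equation} \label{eq:uniform}
    \limsup_{n \to \infty} \EE\, \frac1n \sum_{k=1}^n \bigl| \tfrac1m H_k^m(\nu_a) - \gamma \bigr| = O(\eps_m).
  \end{equation}
  Apply \eqref{eq:inverse} with $\min\{\eps,1-\gamma\}/10$ in place of $\eps$. If $H_n(\theta) \ge \eps n$ and \eqref{eq:growth} fails, then by \eqref{eq:average} the first alternative in \eqref{eq:inverse} holds for at least $\eps n/2$ values of $k$. The average over $k$ in \eqref{eq:uniform} is then at least $\eps(1-\gamma)/4$. For a sufficiently large fixed $m$, Markov's inequality gives the claim.

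  Now suppose, for a contradiction, that also $\gamma\chi < h := \log N$. Choose $\chi' > \chi$ with $\gamma\chi' < h$, increase $C$ so that $C > \chi'$, and put $J = [\chi'n, Cn]$. Write $x = uy$ with $u \in I^n$. By \eqref{eq:separation}, with probability at least $1 - N^{-n}$ the pair $(a,y)$ is such that the numbers $\pi_a(uy)$, $u \in I^n$, are $2^{-Cn}$-separated. Therefore
  \begin{equation} \label{eq:excess}
    H_{Cn}(X|a,y) \ge hn - o(n), \qquad H_{\chi'n}(X|a,y) \le \gamma\chi'n + o(n).
  \end{equation}

  Fix a large $m$ and a past $a_*$, and let $q_j = r_{a_*}(y|_j)$. By H\"older continuity, the ratios $r_{au}(y|_j)/q_j$ converge uniformly as $j \to \infty$, and their moduli stay between two positive constants. Choose $j_0 = j_0(m)$ so that these ratios change by a factor $1 + O(2^{-m})$ after time $j_0$, and so that $|\pi_b - \pi_{b'}| \le 2^{-m}$ whenever the pasts $b,b'$ share their last $j_0$ letters. Let $R$ be $r_a(uy|_{j_0})/q_{j_0}$, rounded to a number of the form $\pm 2^{k/2^m}$ with $k \in \mathbb{Z}$. Here and below, $uy|_j$ means $u$ followed by $y|_j$. Then
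  \[
    r_a(uy|_j) = Rq_j\bigl(1 + O(2^{-m})\bigr)
  \]
  for $j \ge j_0$. As $R$ takes only $O(2^mn)$ values, \eqref{eq:excess} remains true if we condition on $\FF = \sigma(a,y,R)$. So by \eqref{eq:average}, as $n \to \infty$,
  \begin{equation} \label{eq:excess2}
    \frac{1}{m|J|} \int_J H_t^m(X|\FF)\,dt \ge c - o(1), \qquad c = \frac{h - \gamma\chi'}{C - \chi'} > 0.
  \end{equation}

  For $t \in J$ let $j = j(t)$ be the least $j \ge j_0$ with $|Rq_j| \le 2^{-t}$. Write $y = (y|_j)y'$ and $\GG = \sigma(a,R,y|_j)$. Since $j$ is a stopping time, $y'$ has the Bernoulli law and is independent of $(a,u,y|_j)$. Also, $\GG$ and $y'$ together generate $\FF$. The event $E = \{ |Rq_{j_0}| > 2^{-\chi'n} \}$ belongs to $\GG$, and $\PP(E) \to 1$ by the ergodic theorem. On $E$ we have $|Rq_j| \asymp 2^{-t}$ and
  \[
    X = Z + Rq_j\pi_b(y') + O(2^{-t-m}),
  \]
  where $Z = t_a(uy|_j)$ and $b = a_*y|_j$. Let $\theta$ be the conditional law of $Z/(Rq_j)$ given $\GG$ and $\lfloor 2^tZ \rfloor$. On $E$ the diameter of its support is bounded independently of $m$ and $n$. The term $Rq_j\pi_b(y')$ is $\FF$-measurable, and $y'$ is independent of $Z$ given $\GG$. Hence, for large $n$,
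  \begin{align}
    H_t^m(X|\FF) &\le \EE\bigl( 1_E H_m(\theta) \bigr) + O(1), \label{eq:first} \\
    H_t^m(X|a) &\ge H_t^m(X|\GG,\lfloor 2^tZ \rfloor) \ge \EE\bigl( 1_E H_m(\theta * \nu_b) \bigr) - O(1). \label{eq:second}
  \end{align}
  By the choice of $j_0$, we may replace $b$ by $a^{n+j}$ in \eqref{eq:second}.

  Let $t$ be uniform in $J$. On $E$ the function $j(t)$ is at most $Cn$ and takes each value on an interval of bounded length. So the law of $a^{n+j}$ on $E$ is at most $C'\PP$, with $C'$ independent of $m$ and $n$. Take $\eps = c/(3+3C')$ in the claim. By \eqref{eq:excess2} and \eqref{eq:first}, if first $m$ and then $n$ are large, the three events $E$, $H_m(\theta) \ge \eps m$, and $a^{n+j} \in \Omega_m$ occur together with probability at least $c/2$. There we use \eqref{eq:growth} with $m$ in place of $n$, and elsewhere we use $H_m(\theta * \nu) \ge H_m(\nu) - O(1)$. The mean of $\frac1m H_t^m(X|a)$ tends to $\gamma$ as $n \to \infty$, so \eqref{eq:second} gives
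  \[
    \gamma \ge \gamma + c\delta/2 - O(\eps_m).
  \]
  This is false for large $m$.
\end{proof}

Our main result is the following.

\begin{theorem} \label{thm:main}
  Consider any configuration of balls in $\R^3$, and let $P(s) = 0$.
  \begin{enumerate}
    \item[(i)] If the centres are not coplanar, then
    \[
      \dimh(K) = \dimm(K) = 2s.
    \]
    \item[(ii)] If the centres are coplanar, then $\dimh(K) = \dimm(K) = 2s' < 2s$, where $s'$ is the root of Bowen's equation for the billiard in their plane.
  \end{enumerate}
  In particular, if $\kappa \ge 4$, then the dimension is continuous at a configuration if and only if its centres are not coplanar.
\end{theorem}

The lower bound in (i) is obtained as follows. By \S \ref{sec:construction}, it is enough to show that $d^u \ge \diml(\mu_I)$ for a twisted alphabet. Collapsing the strong unstable curves in the unstable manifold with past $a$ gives a function $\pi_a$ which satisfies \eqref{eq:affine}, and we have to prove \eqref{eq:separation}. If $\pi_a(x)$ and $\pi_a(x')$ are extremely close, then the chord between the two points stays close to $L$ for a long time under backward iteration. As a function of the past, this chord is essentially the difference of two analytic graphs. The difference cannot shrink faster than exponentially, so at least half of the time it belongs, after normalization, to a compact family. At each such time, (T2) and (T3) give the chord a definite chance to leave $L$.

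The last assertion of the theorem follows from (i), (ii), and the next lemma, because for $\kappa \ge 4$ the non-coplanar configurations are open and dense.

\begin{lemma} \label{thm:continuity}
  The number $s$ depends continuously on the configuration.
\end{lemma}

\begin{proof}
  By \eqref{eq:pressure}, $P(t)$ is an infimum of continuous functions of the configuration, so $s$ is upper semicontinuous. Let $\mu$ attain the maximum in \eqref{eq:variational}, and regard it as a fixed measure on itineraries. If $\chi_1 < \chi_2$, then by Lemma \ref{thm:katok} its exponents, and hence $\diml(\mu)$, are continuous at the given configuration. If $\chi_1 = \chi_2$, we use the bound $\diml(\mu) \ge 2h/(\chi_1+\chi_2)$, which holds for every configuration by Ruelle's inequality. Its right-hand side is continuous, since $\chi_1+\chi_2 = \int \log|\det B|\,d\mu$, and it equals $s$ at the given configuration. In both cases $s$ is lower semicontinuous.
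\end{proof}

\section{Proof of the main result} \label{sec:proof}

We begin with the upper bound. It is the covering argument of \cite{DouadyOesterle} and \cite{Falconer}, with neighbourhoods of graphs in place of balls.

\begin{lemma} \label{thm:upper}
  For every configuration, $\dimum(K) \le 2s$.
\end{lemma}

\begin{proof}
  We may assume that $s < 2$. Fix $t \in (s,2]$. For each $z \in K$, modify the chart at $z$ by an affine map so that it is centred at $z$ and has $E^u_z$ and $E^s_z$ as coordinate planes, without changing $d\xi$ on $E^u_z$ or $d\eta$ on $E^s_z$. A \emph{slab} of thickness $r$ at $z$ is the part of the box $\{|\xi|,|\eta| \le \delta\}$ where $|\xi - g(\eta)| \le r$, for some $\tau$-Lipschitz map $g \colon \R^2 \to \R^2$. The difference of two points of a slab is within $O(r)$ of a narrow cone around $E^s$. So if $\tau$ and $\delta$ are small, then $S \cap \iota S'$ has diameter $O(r)$ for any two slabs $S,S'$ of thickness $r$. Since $\iota K = K$, it suffices to cover $K$ by $O(r^{-t})$ slabs of thickness at most $r$.

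  Let $q$ be large. In the charts at $z$ and $F^qz$ we have
  \[
    F^q(\xi,\eta) = (A\xi + e_1(\xi,\eta),\, A'\eta + e_2(\xi,\eta)),
  \]
  where $A = B_q(z)$ and $\|A^{-1}\|, \|A'\| \le \frac14$. If $\delta$ is small in terms of $q$, then $e_1$ and $e_2$ are $\tau/10$-Lipschitz on the box, and we extend them to $\R^4$ with the same constant. Given a slab at $F^qz$, put
  \[
    \Phi(\xi,\eta) = A\xi + e_1(\xi,\eta) - g(A'\eta + e_2(\xi,\eta)).
  \]
  The map $\Phi - A\xi$ is $\tau/2$-Lipschitz in each variable. By the contraction principle, the zero set of $\Phi$ is the graph of a $\tau$-Lipschitz map $\tilde g$, and $|\Phi| \le r$ implies $|A(\xi - \tilde g(\eta))| \le 2r$.

  Let $\alpha_1 \ge \alpha_2$ be the singular values of $A^{-1}$. The ellipse $\{|A\xi| \le 2r\}$ is covered by one disc of radius $2\alpha_1r$, and also by $O(\alpha_1/\alpha_2)$ discs of radius $2\alpha_2r$. Use the first cover if $t \le 1$ and the second otherwise. Within the box at $z$, the preimage of our slab is then covered by $k(z)$ slabs of thickness $\beta(z)r$, where
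  \[
    \beta(z) \le \tfrac12, \qquad k(z)\beta(z)^t \le C_0\,\fii^t(B_q(z)^{-1}),
  \]
  and $C_0$ is absolute. As $P(t) < 0$, we may fix $q$ so that $C_0S_q(t) \le \frac12$.

  Let $n(z)$ be the least $n$ with $\prod_{j<n}\beta(F^{jq}z) \le r$. This product is then comparable to $r$. There is $d$ such that, if $y \in K$ has the same itinerary as $z$ on $[-d,nq+d]$, then $F^{jq}y$ lies in the box at $F^{jq}z$ for $0 \le j \le n$. Take $n = n(z)$ and pull back the last box, which is a slab of thickness $1$. We find that this cylinder set is covered by
  \[
    O(r^{-t}) \prod_{j<n} C_0\,\fii^t\bigl(B_q(F^{jq}z)^{-1}\bigr)
  \]
  slabs of thickness at most $r$. Choose one $z$ for each cylinder set that arises in this way. The total number of slabs is $O(r^{-t})\sum_n \kappa^{2d+1}(C_0S_q(t))^n = O(r^{-t})$.
\end{proof}

In the next five lemmas $I$ is a twisted alphabet, and constants may depend on $I$.

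\begin{lemma} \label{thm:projection}
  Let $\psi_z$ be a continuous choice of unit linear functionals with kernel $L(z)$. There are functions $\pi_a$ satisfying all hypotheses of Proposition \ref{thm:entropy}, except possibly \eqref{eq:separation}, such that $\chi = \chi_1(\mu_I)$ and
  \begin{equation} \label{eq:linear}
    \pi_a(x') - \pi_a(x) = c(a,x)\bigl( \psi_{(a,x)}(v) + O(|v|^2) \bigr),
  \end{equation}
  where $v = v(a;x,x')$ and $|c(a,x)| \asymp 1$. Moreover, if $x|_n \ne x'|_n$, then
  \begin{equation} \label{eq:apart}
    |v(a;x,x')| \ge C^{-1}\|\BB^n(a,x)\|^{-1}.
  \end{equation}
\end{lemma}

\begin{proof}
  Define the H\"older continuous function $\rho$ by $\psi_z = \rho(z)\,\psi_{Tz} \circ \BB^1(z)$, and let $\rho_n(z) = \prod_{j<n}\rho(T^jz)$. By \eqref{eq:cone},
  \[
    |\rho_n(z)| = \|\BB^n(z)|_{L(z)}\|/|\det \BB^n(z)| \asymp \|\BB^n(z)^{-1}\|.
  \]
  Thus the norms of $\BB^n$ and of its inverse are both comparable to multiplicative cocycles. For $w \in I^n$, the $j$th of the $n$ factors of $\BB_w(a;x,x')$ differs from that of $\BB^n(a,wx)$ by $O(\vartheta^{n-j})$, by \eqref{eq:secant}. These errors are summable, so expanding the products gives
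  \begin{equation} \label{eq:comparable}
    \|\BB_w(a;x,x')^{\pm1}\| \le C\|\BB^n(a,wx)^{\pm1}\|.
  \end{equation}
  Chords between futures with different first letters have length bounded from below. Applying \eqref{eq:chords} to the common beginning of $x$ and $x'$, we obtain \eqref{eq:apart}.

  For points $z,y$ with the same past, let $v_n = v(T^{-n}z,T^{-n}y)$ and
  \[
    \Delta(z,y) = \lim_{n \to \infty} \psi_{T^{-n}z}(v_n)/\rho_n(T^{-n}z).
  \]
  By \eqref{eq:comparable}, $|v_n| \le C|\rho_n(T^{-n}z)||v_0|$. By \eqref{eq:secant}, consecutive terms of the sequence differ by $O(|v_n|^2/|\rho_n|) = O(|\rho_n||v_0|^2)$. Hence the limit exists uniformly, and
  \[
    \Delta(z,y) = \psi_z(v_0) + O(|v_0|^2), \qquad \Delta(T^{-1}z,T^{-1}y) = \rho(T^{-1}z)\Delta(z,y).
  \]
  Let $z'$ also have this past. The limit $c(z,z') = \lim \rho_n(T^{-n}z')/\rho_n(T^{-n}z)$ exists, is H\"older continuous, and has modulus comparable to $1$. Since chords are additive and $\psi_{T^{-n}z} - \psi_{T^{-n}z'} \to 0$, we have
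  \[
    \Delta(z,y) - \Delta(z,z') = c(z,z')\Delta(z',y).
  \]
  Fix a future $x_*$ and put $\pi_a(x) = \Delta((a,x_*),(a,x))$. The identities above give \eqref{eq:linear} with $c(a,x) = c((a,x_*),(a,x))$. They also give \eqref{eq:affine} with
  \[
    r_a(i) = c(a,ix_*)\rho(a,ix_*) = \rho(a,ix)\,c(a,ix)/c(ai,x)
  \]
  for every $x$. So $|r_a(x|_n)| \asymp |\rho_n(a,x)|$, which shows that $r_a(w) \to 0$ uniformly and that $\chi = \chi_1$.
\end{proof}

We now use analyticity. The map $F$ extends holomorphically to a complex neighbourhood of $K$, and $K$ is a hyperbolic set for the extension. Its local stable manifolds, which consist of the points whose forward orbits stay within a fixed small distance $\epsilon_*$ of a given orbit, are complex submanifolds.

By the stable manifold theorem we can fix a small $\delta > 0$, and then $m_0$, so that the following holds for every alphabet. In the chart at $p$, each point $(a,x)$ has $|\xi|,|\eta| \le \delta/4$. Its complex local stable manifold meets $\{|\xi|,|\eta| < 2\delta\}$ in the graph of a holomorphic map $\xi = g_x(\eta)$ with $\|Dg_x\| \le \frac14$, which depends only on $x$ and does so continuously. The orbits of the points of this graph stay within $\epsilon_*/2$ of the orbit of $(a,x)$, and $T$ maps the graph of $g_{ix}$ into the part of the graph of $g_x$ over $|\eta| \le \delta/2$.

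We write $\|f\|$ and $\|f\|'$ for the suprema of $|f|$ over the complex balls $|\eta| \le \delta$ and $|\eta| \le \delta/2$, respectively.

\begin{lemma} \label{thm:graphs}
  There are $C \ge 2$ and a Lipschitz function $J$ with values in $GL_2(\R)$ such that, with $f = g_{x'} - g_x$,
  \begin{enumerate}
    \item[(i)] $v(a;x,x') = J(a,x)f(\eta(a,x)) + O\bigl((\|f\|')^2\bigr)$,
    \item[(ii)] $\|f\|' \ge C^{-n}$ if $x|_n \ne x'|_n$,
    \item[(iii)] $\|g_{ix'} - g_{ix}\| \le C\|f\|'$ for every $i \in I$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\eta = \eta(a,x)$ and $\eta' = \eta(a,x')$. The two points lie on one local unstable manifold, so $|\eta'-\eta| \le |v|$ and $\eta' - \eta = Uv + O(|v|^2)$, where $E^u_{(a,x)}$ is the graph of $U$. From
  \[
    v = f(\eta) + g_{x'}(\eta') - g_{x'}(\eta)
  \]
  we get $|v| \le 2\|f\|'$, and (ii) follows from \eqref{eq:apart}. Cauchy's estimate gives $Df(\eta) = O(\|f\|')$, and so (i) holds with $J = (\id - Dg_x(\eta)U)^{-1}$. This is a smooth function of $E^s$ and $E^u$ at $(a,x)$, and hence Lipschitz.

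  In (iii) we may assume that $d = \|f\|'$ is small. By (ii), $x$ and $x'$ then have a long common beginning. Let $y$ be a point of the graph of $g_{ix}$ over $|\eta| \le \delta$. Then $Ty$ lies on the graph of $g_x$ over $|\eta| \le \delta/2$, so it is within $d$ of a point $y'$ of the graph of $g_{x'}$. The point $T^{-1}y'$ and its first $\ell$ iterates under $F$ are within $O(d)$ of the corresponding iterates of $y$, and therefore within $\epsilon_*$ of those of $(a,ix')$. The later iterates follow the orbit of $(ai,x')$. So $T^{-1}y'$ lies on the graph of $g_{ix'}$. This Lipschitz graph thus passes within $O(d)$ of $y$.
\end{proof}

We say that a pair of distinct futures $x,x'$ is \emph{$A$-doubling} if $\|g_{x'} - g_x\| \le A\|g_{x'} - g_x\|'$.

\begin{lemma} \label{thm:escape}
  For every $A$ there is $k$ with the following property. If $x,x'$ is an $A$-doubling pair with $x|_k = x'|_k$, then there is $w \in I^k$ such that
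  \[
    |\pi_a(x') - \pi_a(x)| \ge \tfrac1k \|g_{x'} - g_x\|'
  \]
  for every past $a$ that ends with $w$.
\end{lemma}

\begin{proof}
  Otherwise, take a counterexample $x_k,x_k'$ for each $k$, and let $f_k = g_{x_k'} - g_{x_k}$. Then $\|f_k\|' \to 0$. By Montel's theorem we may pass to a subsequence along which $x_k \to x$ and $f_k/\|f_k\|'$ converges, locally uniformly on $|\eta| < \delta$, to a holomorphic map $f$ with $\|f\|' = 1$.

  Every past $a$ is a limit of pasts at which the inequality fails for $x_k,x_k'$. By \eqref{eq:linear} and Lemma \ref{thm:graphs}(i), it follows that
  \[
    J(a,x)f(\eta(a,x)) \in L(a,x)
  \]
  for all $a$. By (T2), $f$ vanishes on $\{\eta(a,x) : a \in I^-\}$. Apply (T3), transported by $\iota$, to the components of $f$ and then repeatedly to their derivatives. All derivatives of $f$ vanish on this set, so $f = 0$. This is a contradiction.
\end{proof}

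\begin{lemma} \label{thm:separation}
  The functions $\pi_a$ satisfy \eqref{eq:separation}.
\end{lemma}

\begin{proof}
  Let $x|_n \ne x'|_n$ and $q \ge n$. For each $j \ge 0$ write $a = a^{(j)}w_j$ with $w_j \in I^j$, and put $f_j = g_{w_jx'} - g_{w_jx}$. Let $C$ be as in Lemma \ref{thm:graphs}, and large enough that $\|f_0\| \le C$. Put $A = C^8$, and call $j$ a \emph{doubling time} if the pair $w_jx, w_jx'$ is $A$-doubling.

  By Lemma \ref{thm:graphs}(iii), we always have $\|f_{j+1}\| \le C\|f_j\|$, and $\|f_{j+1}\| \le CA^{-1}\|f_j\|$ unless $j$ is a doubling time. If $b$ of the times in $[0,q)$ are not doubling, then by Lemma \ref{thm:graphs}(ii),
  \[
    C^{-2q} \le \|f_q\| \le C^{q+1}A^{-b}.
  \]
  So $b \le q/2$, for every past $a$.

  Let $k$ be given by Lemma \ref{thm:escape}. Put $j_0 = 0$, and let $j_{i+1}$ be the first doubling time that is at least $j_i + k$. These are stopping times for the filtration generated by the words $w_j$, and at least $q/(2k) - 1$ of $j_1,j_2,\ldots$ are less than $q$. Call the time $j = j_i$ a \emph{success} if $a^{(j)}$ ends with the word that Lemma \ref{thm:escape} provides for $w_jx,w_jx'$. Given $w_j$, this has probability $N^{-k}$, and the outcome is determined by $w_{j+k}$. Hence the probability of no success before time $q$ is at most $(1-N^{-k})^{q/(2k)-2}$.

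  If $j < q$ is a success, then by \eqref{eq:affine},
  \[
    |r_{a^{(j)}}(w_j)|\,|\pi_a(x') - \pi_a(x)| \ge \tfrac1k\|f_j\|' \ge \tfrac1k C^{-2q}.
  \]
  The numbers $r_a(w)$ are bounded, so it remains to take $q$ to be a large multiple of $n$.
\end{proof}

\begin{lemma} \label{thm:measure}
  The measure $\mu_I$ has dimension at least $2\diml(\mu_I)$.
\end{lemma}

\begin{proof}
  The involution $\iota$ preserves $\mu_I$ and conjugates $T$ to $T^{-1}$, so $d^s = d^u$. By Theorem \ref{thm:LY} it suffices to show that $d^u \ge \diml(\mu_I)$. In the coordinate $\xi$, the unstable conditional measure is the law of $\Xi = \xi(a,x)$ given $a$. It is exact dimensional, so $H_t(\Xi|a)/t \to d^u$, where we now use squares of side $2^{-t}$.

  Let $\eps > 0$, $t = (\chi_2+\eps)n$, and $u = x|_n$. By \eqref{eq:apart}, with probability tending to one, all points of the slice that lie in the square of $\Xi$ have the same first $n$ letters. So the entropy of $u$, given $a$ and this square, is $o(n)$. By \eqref{eq:linear}, $\pi_a(x)$ is a Lipschitz function of $\Xi$. With $h = \log N$, we obtain
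  \[
    H_t(\Xi|a) \ge hn + H_t(\Xi|a,u) - o(n) \ge hn + H_t(\pi_a(x)|a,u) - o(n).
  \]
  Given $a$ and $u$, the law of $\pi_a(x)$ is a copy of $\nu_{au}$ scaled by $r_a(u)$. The past $au$ has law $\PP$, and $\frac1n\log|r_a(u)| \to -\chi_1$ in $L^1$. By Lemmas \ref{thm:projection} and \ref{thm:separation}, Proposition \ref{thm:entropy} applies, and the last entropy is $\gamma(t - n\chi_1) + o(n)$ with $\gamma \ge \min\{1,h/\chi_1\}$. Letting $n \to \infty$ and then $\eps \downarrow 0$ gives
  \[
    d^u \ge \frac{h + \gamma(\chi_2-\chi_1)}{\chi_2} \ge \diml(\mu_I). \qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Suppose that the centres are not coplanar. By Lemma \ref{thm:upper}, we only need $\dimh(K) \ge 2s$. Let $\mu$ attain the maximum in \eqref{eq:variational}; it has positive entropy. If $\chi_1 = \chi_2$, then $\mu$ has dimension $2s$ by Theorem \ref{thm:LY}. Otherwise, Proposition \ref{thm:construction} below provides twisted alphabets with $\diml(\mu_I) > s - \eps$ for every $\eps > 0$, and Lemma \ref{thm:measure} proves (i).

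  If the centres lie in a plane, then so do all trapped trajectories, and $K$ is the horseshoe of a planar billiard. Let $s' > 0$ be the zero of the ordinary pressure of $-t\log\|DF\|$, with the derivative restricted to the parallel bundle. By \cite{McCluskeyManning}, \cite[\S 22]{Pesin}, and time reversal, both dimensions of $K$ equal $2s'$. The equilibrium state $\mu$ at $t = s'$ has full support. By \eqref{eq:mirror}, its parallel exponent is therefore strictly larger than its perpendicular exponent. Thus $\chi_1 < \chi_2$ and $h = s'\chi_2$, so that
  \[
    s \ge \diml(\mu) = \min\{ s'\chi_2/\chi_1,\; s' + 1 - \chi_1/\chi_2 \} > s'. \qedhere
  \]
\end{proof}

\section{On the existence of twisted horseshoes} \label{sec:construction}

In this section the centres are not coplanar. We choose four of them that span a tetrahedron. Its four face normals cannot be pairwise orthogonal, so one of its dihedral angles is not a right angle. We label the balls so that the tetrahedron belongs to $O_1,\ldots,O_4$ and this angle is at the edge joining the centres of $O_1$ and $O_2$.

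The rotations and reflections fixing that edge commute with $F^2$ near $p$. Hence $B_2(p) = \lambda\,\id$ for some real $\lambda$. Along a loop of length $2n$ we call $\lambda^{-n}B_{2n}$ the \emph{normalized matrix}. The point of the construction is that a long stay near $p$ erases the memory of the past, while it distorts angles only by a bounded amount.

For $j \in \{3,4\}$ let $\lb_j = 1j1$, and consider the homoclinic orbit $\cdots \lo\lo\lb_j\lo\lo \cdots$. The normalized matrices of its loops $\lo$ tend to $\id$ exponentially fast in both directions. So the normalized matrices along $\lo^{m_1}\lb_j\lo^{m_2}$ converge, as $m_1,m_2 \to \infty$, to an invertible matrix $Q_j$.

\begin{lemma} \label{thm:loops}
  The matrix $Q_j$ has orthogonal eigenlines $e_j$ and $e_j^\perp$, and the eigenvalue on $e_j$ has strictly larger modulus. The lines $e_3$ and $e_4$ are neither equal nor orthogonal.
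\end{lemma}

\begin{proof}
  The homoclinic trajectory lies in the plane through the centres of $O_1$, $O_2$, and $O_j$. In both directions of time, its parallel and perpendicular bundles converge to the line $e_j \subset E^u_p$ that lies in this plane and to $e_j^\perp$, respectively. These lines are therefore eigenlines of $Q_j$. The ratio of the moduli of the eigenvalues is
  \[
    \prod_{n \in \mathbb{Z}} \frac{1 + \tau_n\beta_n^\parallel}{1 + \tau_n\beta_n^\perp}.
  \]
  By \eqref{eq:mirror} every factor is at least $1$, and some factor exceeds $1$ because the itinerary contains $21j$. The angle between $e_3$ and $e_4$ is the angle between the two planes.
\end{proof}

Fix a closed interval $Y$ of lines which contains $e_3$ and $e_4$ in its interior and contains neither $e_3^\perp$ nor $e_4^\perp$. Put $G_j = Q_j^k$, where $k$ is even and so large that $G_3Y$ and $G_4Y$ are disjoint subsets of the interior of $Y$, and every line is mapped into the interior of $Y$ by $G_3$ or by $G_4$. By compactness there is $\eps_0 > 0$ such that the following statements hold, each occurrence of $G_j'$ standing for an arbitrary matrix within $\eps_0$ of $G_j$.
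\begin{enumerate}
  \item[(a)] The matrices $G_j'$ are invertible. The sets $G_3'Y$ and $G_4'Y$ lie in the interior of $Y$ and are at least $\eps_0$ apart.
  \item[(b)] For every line there is $j$ such that $G_j'$ maps its $\eps_0$-neighbourhood into $Y$.
  \item[(c)] For every line and every $j$ there is $i$ such that $G_j'G_i'Y$ is at least $\eps_0$ away from that line.
\end{enumerate}

For an integer $m$, put $\ltt_j = (\lo^m\lb_j\lo^m)^k$. A \emph{block of type $j$} is a loop $\lo^{m'}\ltt_j\lo^{m'}$ with $m' \ge 0$. Blocks are palindromes. We say that a point \emph{reads} a loop if its itinerary contains this loop from time $0$, preceded and followed by $\lo^m$.

\begin{lemma} \label{thm:blocks}
  Let $(z,y)$ be an unstable pair whose points both read a block of type $j$ and length $\ell$. The normalized matrix $\lambda^{-\ell/2}B_\ell(z,y)$ tends to $G_j$ as $m \to \infty$, uniformly in $m'$, $z$, and $y$. If the itineraries of a second such pair agree with those of $z$ and $y$ on $[-d,\ell+d]$, then the two normalized matrices differ by $O(\vartheta^d)$, uniformly in $m$ and $m'$.
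\end{lemma}

\begin{proof}
  Write the matrix as a product of normalized matrices along loops of length two. Each factor is $\id + O(\vartheta^i)$, where $i$ is the distance to the nearest visit to $O_j$ or to the nearest end of the block. So all partial products and their inverses are bounded in terms of $k$. Consequently, the product changes by at most a constant times the sum of the changes in the factors. For the second pair this sum is $O(\vartheta^d)$.

  For the first claim, cut the block into $k$ pieces $\lo^{m_1}\lb_j\lo^{m_2}$ with $m_1,m_2 \ge m$. Each is preceded and followed by $\lo^m$. By the same estimate, its normalized matrix is within $O(\vartheta^{2m})$ of the corresponding matrix along the homoclinic orbit, which tends to $Q_j$.
\end{proof}

\begin{proposition} \label{thm:construction}
  Let $\mu$ be ergodic for $F$, with $h > 0$ and $\chi_1 < \chi_2$. Then the supremum of $\diml(\mu_I)$ over twisted alphabets $I$ is at least $\diml(\mu)$.
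\end{proposition}

\begin{proof}
  Let $\delta > 0$ be small compared with $h$, $\chi_1$, and $\chi_2-\chi_1$, and let $K_0$ be given by Lemma \ref{thm:katok}. We take first $m \ge m_0$ large, and then $n$ large and divisible by $4$. Extend each word $w_0 \cdots w_n$ of $K_0$ to a loop $U = 1\,i\,w_0 \cdots w_n\,i'\,1$, and put $W = \lo^mU\lo^m$. The reverse of $W$ is denoted by $\overline W$.

  We claim that there are lines $k_W$ and $i_W$ with the following property. For every $z$ that reads $W$, the matrix $B$ along $W$, divided by its norm, is within $o(1)$ of a rank one matrix with kernel $k_W$ and image $i_W$. The error is uniform in $z$ and $W$ as $m,n \to \infty$.

  Indeed, by Lemma \ref{thm:katok}, the ratio of the singular values along a subword of $U$ is exponentially small in the length of the subword. Appending one step moves the least expanded direction by at most a constant times this ratio, see \cite{BochiGourmelon}. So the least expanded direction along $U$ agrees with that along its first $j$ steps, up to an error exponentially small in $j$. For a large fixed $j$, the variation of the latter direction with $z$ tends to zero as $m,n \to \infty$. The image of the most expanded direction is treated in the same way, using the last $j$ steps. Finally, as in Lemma \ref{thm:blocks}, the normalized matrices along the two pieces $\lo^m$ of $W$ are bounded, have bounded inverses, and vary with $z$ by $O(\vartheta^{2m} + \vartheta^n)$. This proves the claim, and the same argument applies to $\overline W$.

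  To each $W$ we attach the loop
  \[
    \ltt_{j_1}\ltt_{j_2}W\ltt_{j_3}\ltt_{j_4}, \qquad \text{whose reverse is} \qquad \ltt_{j_4}\ltt_{j_3}\overline W\ltt_{j_2}\ltt_{j_1}.
  \]
  Here $j_3$ and $j_2$ are given by (b) for the lines $i_W$ and $i_{\overline W}$, respectively. Then $j_1$ is given by (c) for $k_W$ and $j_2$, and $j_4$ by (c) for $k_{\overline W}$ and $j_3$. These loops and their reverses are the \emph{main letters}. Their common length $\ell$ and the length of $\ltt_j$ are divisible by $4$, so there are blocks $\ls_3$ and $\ls_4$ of types $3$ and $4$ and length $\ell$. The alphabet $I$ consists of the main letters together with $\ls_3$ and $\ls_4$. All its letters begin and end with $\lo^m$.

  We check (T1). For $\ls_3$ and $\ls_4$ it follows from Lemma \ref{thm:blocks} and (a). In a main letter, the first two blocks move $Y$ at least $\eps_0$ away from $k_W$. The loop $W$ then moves it into the $\eps_0$-neighbourhood of $i_W$, and the last two blocks move it into the interior of $Y$. The reversed letters behave in the same way.

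  This argument also shows that a main letter expands vectors in $Y$ by a factor comparable to the norm along $U$, with constants independent of $n$. So the logarithm of this factor is within $n\delta + O(1)$ of $n\chi_2$, and the logarithm of the modulus of the determinant is within $2n\delta + O(1)$ of $n(\chi_1+\chi_2)$. For the two remaining letters both logarithms are $O(n)$. Since $N \ge 2^{n(h-\delta)}$, the measure $\mu_I$ has entropy at least $n(h-\delta)$ and, for large $n$, exponents $n(\chi_i + O(\delta))$. Thus $\diml(\mu_I) \ge \diml(\mu) - O(\delta)$.

  It remains to prove (T2) and (T3), for which we use only the letters $\ls_3$ and $\ls_4$. Let $0 < \eps < \eps_0$. The constants in $O(\eps)$ below depend only on $G_3$ and $G_4$. Let $R$ be an upper bound for the numbers $\|G_i'\|\|(G_j')^{-1}\|$. If $m$ is large, then $R\vartheta^\ell \le \frac12$ and, by Lemma \ref{thm:blocks},
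  \begin{equation} \label{eq:special}
    \|\lambda^{-\ell/2}\BB_{\ls_j}(a;x,x') - G_j\| \le \eps.
  \end{equation}
  Hence for $w \in \{\ls_3,\ls_4\}^q$ the matrices $\BB_w(a;x,x')^{\pm1}$ increase angles by a factor of at most $R^q$. Moreover, if $m$ is large, then for all pasts and futures
  \begin{equation} \label{eq:distortion}
  \begin{split}
    \|\BB_w(a';x,x')^{-1}\BB_w(a;x,x') - \id\| &\le \eps, \\
    \|\BB_w(a;y,y')\BB_w(a;x,x')^{-1} - \id\| &\le \eps.
  \end{split}
  \end{equation}
  To see the first inequality, let $A_r$ and $A_r'$ be the normalized factors that belong to the $r$th letter of $w$, for the pasts $a$ and $a'$. By Lemma \ref{thm:blocks}, $A_r - A_r' = O(\vartheta^{2m+(r-1)\ell})$. The consecutive terms of the sequence $(A_r' \cdots A_1')^{-1}A_r \cdots A_1$ thus differ by $O(R^r\vartheta^{2m+(r-1)\ell})$, and these errors add up to $O(\vartheta^{2m})$. The second inequality is proved in the same way, starting from the last letter.

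  Let $V \colon I^- \to \R^2 \setminus \{0\}$ be Lipschitz, let $x,x' \in I^+$, and let $w = \ls_3^q$. As $a$ varies, the direction of $V(aw)$ varies by $O(\vartheta^{q\ell})$. Since $R^q\vartheta^{q\ell} \to 0$, the first inequality in \eqref{eq:distortion} shows that for large $q$
  \begin{equation} \label{eq:flat}
    \text{the line of } \BB_w(a;x,x')^{-1}V(aw) \text{ varies by } O(\eps) \text{ with } a \in I^-.
  \end{equation}

  Suppose that $V$ violates (T2) for the future $x$. Then $V$ does not vanish on the pasts ending with some word $u$. Replacing $V(a)$ by $\BB_u(a;x,x)^{-1}V(au)$ and $x$ by $ux$, we may assume that $V$ vanishes nowhere. By \eqref{eq:flat} with $x' = x$, the line $L(a,wx)$ varies by $O(\eps)$ with $a$. But by (a), its values for pasts ending with $\ls_3$ and with $\ls_4$ are at least $\eps_0$ apart. So (T2) holds if $\eps$ is small.

  For (T3), apply \eqref{eq:flat} to $V(a) = v(a;x,x')$ with any $x \ne x'$. By \eqref{eq:chords}, we obtain futures $y \ne y'$ and a line $L_0$ such that $v(b;y,y')$ makes an angle $O(\eps)$ with $L_0$ for every past $b$.

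  Suppose that a $C^2$ function vanishes on the slice with past $a$, and that its gradient does not. The gradient is then bounded away from zero on the futures beginning with some word $u$. Let $w \in \{\ls_3,\ls_4\}^q$. The points $\xi(a,uwx)$, $x \in I^+$, form a subset of diameter $O(\vartheta^{q\ell})$ of a regular level curve. So the lines of the chords $v(a;uwx,uwx')$, $x \ne x'$, are within $O(\vartheta^{q\ell})$ of each other. The matrices $\BB_u(a;wx,wx')$ also vary by $O(\vartheta^{q\ell})$, so the same holds for the chords $v(au;wx,wx')$. Here the constants do not depend on $q$.

  By the second inequality in \eqref{eq:distortion}, for all large $q$ the lines of the chords $v(auw;x,x')$, $x \ne x'$, are within $O(\eps)$ of each other. One of these chords is $v(auw;y,y')$, so they are all within $O(\eps)$ of $L_0$. This applies to $w\ls_j$ as well as to $w$, and
  \[
    v(auw\ls_j;x,x') = \BB_{\ls_j}(auw;x,x')\,v(auw;\ls_jx,\ls_jx').
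  \]
  By \eqref{eq:special}, both $G_3L_0$ and $G_4L_0$ are within $O(\eps)$ of $L_0$. For small $\eps$ this is impossible, since by Lemma \ref{thm:loops} the matrices $G_3$ and $G_4$ have no common eigenline. Hence (T3) holds.
\end{proof}

\section{Examples and remarks} \label{sec:examples}

\begin{example}
  Place four unit balls at the vertices of a regular tetrahedron with edge $d$, as in \cite{EberspacherMainWunner}. The no-eclipse condition holds exactly when $d > 4/\sqrt3$. For every such $d$, the trapped set of the flow has Hausdorff and Minkowski dimension $2s+1$, and this number is continuous in $d$. The family has positive codimension among all configurations, so a theorem about typical configurations would say nothing about it.
\end{example}

\begin{example}
  Place four unit balls at the vertices of a square with side greater than $2\sqrt2$, and raise one of them to a small height $\eps \ge 0$. For $\eps = 0$ the dimension of $K$ is $2s'$. As $\eps \downarrow 0$, it tends to the strictly larger number $2s$ computed for the square. Thus the perpendicular expansion has no effect on the dimension for the square itself, but it has a definite effect after an arbitrarily small perturbation.
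\end{example}

\begin{example}
  Take unit balls centred at $(-d,0,0)$, $(d,0,0)$, $(0,3,0)$, and $(0,0,d)$, with $d$ large. The periodic trajectory with itinerary $1,3,2,3$ meets $O_1$ and $O_2$ orthogonally, and meets $O_3$ with $\cos\phi \asymp 1/d$. By \eqref{eq:mirror}, its unstable eigenvalues have moduli comparable to $d^6$ and $d^2$. So $\chi_2/\chi_1 \to 3$ on this orbit. The bunching inequality $\chi_2 < 2\chi_1$, which is the usual condition for $C^1$ holonomies, fails, and Theorem \ref{thm:main}(i) still applies.
\end{example}

We close with a consequence and some problems that remain open.

\begin{remark}
  (1) By \cite[Theorem 1]{NSZ}, the number of scattering resonances with modulus in $[r,r+1]$, in a strip of fixed width below the real axis, is $O(r^{\nu+\eps})$ for every $\eps > 0$, where $2\nu+1$ is the upper Minkowski dimension of the trapped set of the flow. For balls in $\R^3$, Theorem \ref{thm:main} identifies $\nu$ as $s$ or $s'$.

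  (2) In the proof of Theorem \ref{thm:main}(i), roundness is used only for the four obstacles in \S \ref{sec:construction}. The statement therefore holds for any family of real analytic, positively curved obstacles that satisfies the no-eclipse condition and includes four balls with non-coplanar centres. Which families of general convex obstacles satisfy $\dimh(K) < 2s$?

  (3) For balls in $\R^d$ with $d \ge 4$, one would have to project the unstable slices to spaces of dimension greater than one, where Proposition \ref{thm:entropy} does not apply. We expect the pressure formula to hold whenever the centres do not lie in a hyperplane.

  (4) The formula of \cite{HuntOttYorke} concerns the natural measure, which is the equilibrium state of $-\log|\det B|$. We do not determine its dimension, because our lower bound comes from dominated subsystems. If the centres are not coplanar, does every equilibrium state $\mu$ of a H\"older continuous potential have dimension $2\diml(\mu)$?
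\end{remark}

\end{document}
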